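\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\setminus}{\smallsetminus}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bdy}{\partial}
\newcommand{\cover}[1]{\widetilde{#1}}
\newcommand{\win}{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{define}{Definition}
\newtheorem*{example}{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Full Heegaard Splittings and Hyperbolic Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Heegaard splitting is {\em full} if the boundaries of any two
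essential disks, one from each handlebody, fill the splitting surface.
We prove that the genus of a full splitting is at most a universal
constant times the hyperbolic volume, and so is at most linear in the
size of any triangulation.  Both bounds are optimal up to the
constant.
\end{abstract}
\maketitle

\section{Introduction}

A Heegaard splitting $M = V \cup_H W$ has the {\em disjoint curve
property} if some essential curve in $H$ misses both an essential disk
of $V$ and an essential disk of $W$.  Otherwise the splitting is {\em
full}.  Schleimer~\cite{Schleimer04} proved that a full splitting of a
closed three-manifold built from $t$ tetrahedra has genus at most
$2^{O(t^2)}$.  This left the true order of growth open.  Here we
determine it: the largest possible genus is linear in $t$.  In fact
the genus is at most linear in the hyperbolic volume of $M$.  As far
as we know, no bound depending only on the volume was previously
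available.

The proof realizes $H$ as a minimal surface.  Each handlebody then
contains an interval bundle which covers all of $H$ except for a
region whose area and perimeter are controlled by the volume.  Each
handlebody also has an essential disk which nearly avoids its bundle.
As $H$ is negatively curved, the two disk boundaries are confined to a
subsurface of small Euler characteristic.

In Section~\ref{Definitions} we fix terminology, construct examples
with linear growth, and state the theorems.  Section~\ref{Minimal}
collects the estimates for minimal surfaces.  The interval bundles are
built in Section~\ref{Windows}, where the theorems are proved.  Some
questions are gathered in Section~\ref{Questions}.

Several ideas are borrowed.  Hass~\cite{Hass95} used the nearly
parallel sheets of a minimal surface of large genus to find annuli in
its complement.  Schleimer~\cite{Schleimer04} applied interval bundles
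between parallel sheets to the disjoint curve property, working with
almost normal surfaces.  Filling in the trivial holes of such a bundle
is a familiar step; compare Lackenby~\cite{Lackenby09}.  Colding and
Gabai~\cite{ColdingGabai18} used index one minimal surfaces to bound
the genus of irreducible splittings of a given non-Haken manifold.

\section{Definitions and examples}
\label{Definitions}

Throughout, $M$ is a closed, connected, orientable three-manifold and
$M = V \cup_H W$ is a Heegaard splitting of genus $g = g(H) \geq 2$.
We write $a \lesssim b$ if $a \leq Cb$ for a universal constant $C$.
In particular $C$ depends on neither $M$ nor $g$.

A properly embedded disk in $V$ or $W$ is {\em essential} if its
boundary is essential in $H$.  The splitting is {\em weakly reducible}
if there are disjoint essential disks $D \subset V$ and $E \subset W$.
If there are none it is {\em strongly
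irreducible}~\cite{CassonGordon87}.

\begin{define}
The splitting has the {\em disjoint curve property}~\cite{Thompson99}
if there are essential disks $D \subset V$ and $E \subset W$ and an
essential simple closed curve in $H$ missing $\bdy D \cup \bdy E$.  A
splitting without this property is {\em full}.
\end{define}

So the full splittings are those of distance at least three, in the
sense of Hempel~\cite{Hempel01}.

\begin{remark}
\label{Hyperbolic}
Reducible, toroidal, and Seifert fibred manifolds have no full
splittings~\cite{Hempel01}.  By geometrization~\cite{MorganTian14}, a
manifold with a full splitting is therefore hyperbolic.  If it has a
triangulation with $t$ tetrahedra then straightening gives $\vol(M)
\lesssim t$.  Also, $1 \lesssim \vol(M)$ by the Margulis lemma.
See~\cite{Thurston79}.
\end{remark}

\begin{example}
Let $S$ be a sphere with marked points $p_1, \ldots, p_4$.  Choose
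curves $\alpha_0$ and $\beta_0$, each separating $\{p_1, p_2\}$ from
$\{p_3, p_4\}$, which meet minimally in four points.  They cut $S$
into two squares and four bigons, with a marked point in each bigon.
To one side of $S$ attach a ball $D^2 \times I$, so that $\alpha_0 =
\bdy D^2 \times \{1/2\}$ and the marked points are the ends of two
vertical arcs.  Do the same on the other side using $\beta_0$.  The
four arcs form a link in $S^3$.

Let $n \geq 3$ be odd.  Take the $n$-fold cyclic cover branched over
this link whose monodromy in $S$ is $+1$ about $p_1, p_2$ and $-1$
about $p_3, p_4$.  Then $S$ lifts to a Heegaard surface $H$ of genus
$g = n - 1$.  As $n$ is odd, the preimages $\alpha$ and $\beta$ of
$\alpha_0$ and $\beta_0$ are connected.  They cut $H$ into squares and
$2n$-gons, so they fill.  The first handlebody has the form $F \times
I$ with $\alpha = \bdy F \times \{1/2\}$.  Hence all of its essential
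disks cross $\alpha$.  Likewise all essential disks of the second
handlebody cross $\beta$.

Now reglue the first handlebody by the $k^{\rm th}$ power of the Dehn
twist about $\alpha$, and the second by the $l^{\rm th}$ power of the
twist about $\beta$.  Call the result $M(g,k,l) = V \cup_H W$.
\end{example}

\begin{proposition}
\label{Sharp}
For every even $g \geq 2$ there are $k$ and $l$ so that $H$ is a full
splitting of $M(g,k,l)$, and $M(g,k,l)$ has a triangulation with $t
\lesssim g$ tetrahedra.
\end{proposition}

\begin{proof}
Let $d_\alpha$ and $d_\beta$ be the annular projection distances
of~\cite{MasurMinsky00}.  We use four facts, all with universal
constants.
\begin{itemize}
\item Disjoint curves which cross $\alpha$ are at bounded
$d_\alpha$-distance.
\item The $k^{\rm th}$ power of the twist about $\alpha$ moves
projections by $|k|$, up to bounded error.
\item If $\gamma$ crosses $\alpha$ and $\beta$, then one of
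$d_\alpha(\gamma, \beta)$ and $d_\beta(\gamma, \alpha)$ is bounded.
This is Behrstock's inequality; see~\cite{Mangahas10} for the
uniform constant.
\item If all essential disks of a handlebody cross $\alpha$, then
their boundaries have bounded
$d_\alpha$-diameter~\cite[Theorem~10.1]{MasurSchleimer13}.
\end{itemize}
Fix an integer $L$ much larger than these constants.  By the second
and fourth facts there is $k \in \{0, 3L\}$ with $d_\alpha(\bdy D,
\beta) \geq L$ for all essential disks $D \subset V$.  Choose $l \in
\{0, 3L\}$ so that $d_\beta(\bdy E, \alpha) \geq L$ for all essential
disks $E \subset W$.

Take any such $D$ and $E$.  By the first fact $\bdy D$ crosses
$\beta$.  By the third, $d_\beta(\bdy D, \alpha)$ is bounded.  Thus
$d_\beta(\bdy D, \bdy E) \geq L/2$, and a curve missing both disks
cannot cross $\beta$.  By symmetry it cannot cross $\alpha$.  Since
$\alpha$ and $\beta$ fill, $H$ is full.

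Fix a triangulation of $S^3$ in which the link, and solid torus
neighborhoods of push-offs of $\alpha_0$ and $\beta_0$, are
subcomplexes.  Lift it to the branched cover.  The manifold $M(g,k,l)$
is obtained by regluing the two lifted solid tori.  As $k, l \leq 3L$,
the new meridians are normal curves of length $\lesssim n$.  Subdivide
along these curves, attach meridian disks, and cone off the two
remaining spheres.  The total number of tetrahedra is $\lesssim n$.
\end{proof}

Our main theorem says that these examples have the largest possible
order of growth.

\vspace{2mm}
\noindent
{\bf Theorem~\ref{A}.}
{\em There is a universal constant $C$ so that every full splitting
$H$ of a closed orientable three-manifold $M$ has $g(H) \leq C
\vol(M)$.  Also, $g(H) \leq Ct$ if $M$ has a triangulation with $t$
tetrahedra.}
\vspace{1.5mm}

It follows from a statement about arbitrary splittings.  Call a
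compact subsurface $Z \subset H$ {\em essential} if each of its
components is $\pi_1$-injective and has negative Euler characteristic.
We allow $Z$ to be empty.

\vspace{2mm}
\noindent
{\bf Theorem~\ref{B}.}
{\em Suppose that $M = V \cup_H W$ is hyperbolic.  Then there are
essential disks $D \subset V$ and $E \subset W$, and an essential
subsurface $Z \subset H$ missing both, with
$$\chi(Z) - \chi(H) \lesssim \vol(M) + \log g(H).$$}

So, when the genus is large compared to the volume, almost all of the
topology of $H$ is disjoint from one pair of disks.

\begin{remark}
In Theorem~\ref{A} fullness cannot be weakened to strong
irreducibility.  Casson and Gordon found closed manifolds with
strongly irreducible splittings of arbitrarily large genus;
see~\cite{MSS06}.
\end{remark}

\begin{remark}
The {\em minimal} Heegaard genus of $M$ is $\lesssim \vol(M)$, by the
work of J{\o}rgensen and Thurston~\cite{Thurston79}.  A splitting of
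distance greater than $2g$ has minimal
genus~\cite{ScharlemannTomova06}.  So Theorem~\ref{A} was known for
those splittings.
\end{remark}

\begin{remark}
Volume decreases under hyperbolic Dehn filling.  Hence
Theorem~\ref{A} gives a single bound on the genus of the full
splittings of all closed Dehn fillings of a cusped hyperbolic
manifold.  A bound in terms of $t$ alone cannot do this.
\end{remark}

\section{Minimal surfaces}
\label{Minimal}

From now on $M$ is hyperbolic.  We rely on the following existence
theorem, which was conjectured by Pitts and Rubinstein.

\begin{theorem}{\rm (Ketover, Liokumovich, and Song~\cite{KLS19})}
\label{Existence}
A strongly irreducible Heegaard surface in $M$ is isotopic either to a
minimal surface of index at most one, or to the boundary of a regular
neighborhood of a closed one-sided minimal surface with one vertical
handle attached.
\end{theorem}

For the rest of this section $H \subset M$ is a closed, connected,
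embedded, two-sided minimal surface of genus $g$.  Let $A$ be its
second fundamental form and $K$ its curvature.  The Gauss equation
reads $K = -1 - |A|^2/2$.  Thus $K \leq -1$ and $\area(H) \leq
4\pi(g-1)$.  An open subset of $H$ is {\em stable} if every Lipschitz
function $f$ with compact support in it satisfies
\begin{equation}
\label{Stability}
2 \int_H (-K) f^2 \leq \int_H \left( |\nabla f|^2 + 4 f^2 \right).
\end{equation}
Let $B(x,s)$ denote the open ball in the intrinsic metric of $H$.

\begin{lemma}{\rm (Schoen~\cite{Schoen83})}
\label{Schoen}
If $s \leq 1$ and $B(x,s)$ is stable then $|A(x)| \lesssim 1/s$.
\end{lemma}

The injectivity radius of $M$ plays no role here.  Stability passes to
covers~\cite{FCS80}, so the estimate may be applied in $\HH^3$.

The second half of the next proof adapts an argument of Pogorelov and
of Colding and Minicozzi; see~\cite{ColdingMinicozzi11}.

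\begin{lemma}
\label{OnePoint}
There is a universal constant $c_1$ with the following property.  If
$H$ has index at most one then there is a point $p \in H$ so that $|A|
\leq c_1$ outside $B(p,1/8)$ and
$$\area B(p,1/4) \leq \int_{B(p,1/4)} (-K) \leq c_1.$$
\end{lemma}

\begin{proof}
Let $\sigma > 0$ be the largest $s \leq 1/100$ such that all balls of
radius $s$ are stable.  Then $|A| \lesssim 1/\sigma$ everywhere.  If
$\sigma = 1/100$ then any $p$ will do, by area comparison.

Otherwise choose $p$ with $B(p,2\sigma)$ unstable.  As the index is at
most one, (\ref{Stability}) holds for every $f$ vanishing on this
ball.  In particular $B(x,1/10)$ is stable whenever $x \notin
B(p,1/8)$.  Lemma~\ref{Schoen} now bounds $|A(x)|$.

Let $\rho$ be the distance from $p$, let $f = \max(1 - 2\rho, 0)$, and
let $a = \area B(p,1/2)$.  Multiply $f$ by a $1/\sigma$-Lipschitz
cutoff which is zero on $B(p,2\sigma)$ and one outside $B(p,3\sigma)$.
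We have $-K \lesssim \sigma^{-2}$, and so $\area B(p,3\sigma) \lesssim
\sigma^2$.  Thus the cutoff changes each side of~(\ref{Stability}) by
a bounded amount.  It follows that, for a universal $c$,
$$2 \int_H (-K) f^2 \leq 8a + c.$$
Write the area form as $J \, d\rho \, d\theta$ in polar coordinates
about $p$.  Along each ray $J'' = -KJ$, $J(0) = 0$, and $J'(0) = 1$.
So $J$ and $J'$ are non-negative.  Let $b$ be the smaller of $1/2$ and
the distance along the ray to the cut locus.  Integrating by parts
twice gives
$$\int_0^b J'' f^2 = J'(b) f(b)^2 - 1 + 4 J(b) f(b) + 8 \int_0^b J
\geq 8 \int_0^b J - 1.$$
Integrate over $\theta$ to find $\int_H (-K) f^2 \geq 8a - 2\pi$.
Hence $8a \leq c + 4\pi$, and so $\int_H (-K) f^2$ is bounded.
Finally, $f \geq 1/2$ on $B(p,1/4)$ and $-K \geq 1$.
\end{proof}

The two remaining lemmas concern the intrinsic geometry of $H$.
Subsurfaces are compact, have piecewise smooth boundary, and are
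perturbed into general position without comment.  Complements of
subsurfaces are replaced by their closures.  Set
$$\size(Y) = \area(Y) + \length(\bdy Y).$$

A connected subsurface $Y$ is {\em large} if $\pi_1(Y)$ has
non-abelian image in $\pi_1(H)$.  In this case add to $Y$ its
complementary disks and straighten the boundary curves to geodesics.
The open surface they bound is $\core(Y)$.  If $Y$ is not large set
$\core(Y) = \emptyset$.  Disjoint subsurfaces have disjoint cores.

\begin{lemma}
\label{Isoperimetric}
If $Y \subset H$ is a connected subsurface then
$$\area(Y) \leq \area(\core(Y)) + \length(\bdy Y).$$
\end{lemma}

\begin{proof}
Lift $Y$ homeomorphically to the cover of $H$ given by the image of
$\pi_1(Y)$.  Let $N$ be the convex core of this cover, or any point if
the cover is a plane.  Then $\area(N) = \area(\core(Y))$.  Let $d$ be
the distance from $N$.  Since $K \leq -1$ we have $\Delta d \geq \tanh
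d$ outside $N$.  So the Lipschitz vector field $(\tanh d) \nabla d$
vanishes on $N$, has norm at most one, and has divergence at least one
outside $N$.  Apply the divergence theorem to $Y$.
\end{proof}

\begin{lemma}
\label{SmallLarge}
Every $q \in H$ lies in a large subsurface $\Theta$ with
$\size(\Theta) \lesssim \log g$.
\end{lemma}

\begin{proof}
If $\area(H) \leq 1$ take $\Theta = H$.  Otherwise let $N_s$ be the
closed ball of radius $s$ about $q$ and let $v(s)$ be its area.  For
almost every $s$ the ball is a subsurface and $v'(s) = \length(\bdy
N_s)$; see~\cite{Hartman64}.  Define $s_1$ by $v(s_1) = 1$.  There is
a positive $s_0 \in [s_1 - 1, s_1]$ with $\size(N_{s_0}) \leq 2$.
(Average over this interval if $s_1 \geq 1$, and take $s_0$ close to
zero if not.)

As long as $N_s$ is not large, Lemma~\ref{Isoperimetric} gives $v'
\geq v$.  Thus $N_{s_0 + R}$ is large for some $R \leq 2 + \log
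\area(H)$.  Cut any loop in this ball into segments of length at most
one, and join their ends to $N_{s_0}$ by shortest paths.  This shows
that $\pi_1(N_{s_0 + R})$ is generated by paths of length at most $2R
+ 1$, closed up inside $N_{s_0}$.  Two of these generators fail to
commute in $\pi_1(H)$.  Let $\Theta$ be the union of $N_{s_0}$ with a
thin neighborhood of the two corresponding paths.
\end{proof}

\section{Windows}
\label{Windows}

In this section we find the interval bundles, then find disks which
avoid them, and finally deduce Theorems~\ref{B} and~\ref{A}.

\begin{define}
A {\em window} in the handlebody $V$ is an embedded $I$-bundle $\win
\subset V$, over a compact surface, whose associated $\bdy I$-bundle
is exactly $P = \win \cap H$.  We call $P$ the {\em horizontal
boundary}.  The annuli over the boundary of the base are the {\em
frontier annuli}.  Exchanging the ends of each fibre defines a free
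involution $\iota : P \rightarrow P$.
\end{define}

The base may be disconnected or non-orientable.  The frontier annuli
need not be essential.

\begin{proposition}
\label{BigWindow}
Suppose that the Heegaard surface $H$ is minimal, with index at most
one.  Then $V$ contains a window such that $\size(H \setminus P)
\lesssim \vol(M)$ and such that $\iota$ stretches tangent vectors by a
factor of at most two.
\end{proposition}

\begin{proof}
Take $p$ from Lemma~\ref{OnePoint}.  Let $\cover{H}$ and $\cover{V}$
be the preimages of $H$ and $V$ in $\HH^3$.  A point of $\cover{H}$ is
{\em wild} if it lies over $B(p,1/4)$ and is {\em tame} otherwise.
Let $\cover{H}_0$ be the open set of points whose images are further
than $3/16$ from $p$.  Write $D(x,r)$ for the closed intrinsic ball in
$\cover{H}$.

\vspace{1.5mm}
{\em Local coordinates.}
For $x \in \cover{H}_0$ we have $|A| \leq c_1$ on $D(x,1/16)$.  Two
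such pieces of $\cover{H}$ cannot cross.  So if their centers are at
distance $O(\delta)$ in $\HH^3$, then their tangent planes there
differ by $O(\sqrt{\delta})$.  Hence there is a universal $\delta <
1/1000$, also very small compared to $1/c_1$, for which the following
hold at every $x \in \cover{H}_0$.
\begin{itemize}
\item
The normal exponential map gives coordinates $(y,s) \in D(x,10\delta)
\times (-10\delta, 10\delta)$ near $x$, with $s$ increasing into
$\cover{V}$.  This neighborhood is $1.01$-bilipschitz to the
corresponding Euclidean cylinder.
\item
Every point of $\cover{H}_0$ in $D(x,7\delta) \times (-7\delta,
7\delta)$ lies on a {\em sheet}.  This is a graph $s = f(y)$ over
$D(x,10\delta)$, contained in $\cover{H}$, with $|\nabla f| \leq
1/100$.
\end{itemize}
There are finitely many sheets, and any two are equal or disjoint.
The sheet $s = 0$ is the {\em floor} of $x$.

\vspace{1.5mm}
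{\em Boxes.}
Suppose that $x$ is tame.  Consider the sheets through the tame points
of $D(x,7\delta) \times (-7\delta, 7\delta)$.  If none of these has $0
< f(x) < \delta/10$, call $x$ {\em thick} and set
$$Q_x = D(x,3\delta) \times (0, \delta/20).$$
Note that $\vol(Q_x) \geq \delta^3$.  Otherwise call $x$ {\em thin}.
In this case the lowest of these sheets above the floor is the {\em
ceiling} $f_x$, and we set
$$Q_x = \{ (y,s) : y \in D(x,3\delta), \ 0 < s < f_x(y) \}.$$
In either case the box $Q_x$ misses all of the sheets under
consideration.  In particular it contains no tame point.

We claim that for every $z \in \HH^3$
\begin{equation}
\label{Overlap}
\area \{ x \mbox{ tame} : z \in Q_x \} \leq 60 \delta^2.
\end{equation}
Suppose that $z \in Q_x$.  The vertical segment from $z$ to the floor
of $x$ ends at a point $y(x) \in D(x,3\delta)$, and otherwise lies in
$Q_x$.  Suppose that $z \in Q_{x'}$ as well.  Then $x$ and $x'$ are
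less than $6.2\delta$ apart.  So the sheet through either one misses
the box of the other.  In the coordinates of $x$, let $f$ be the sheet
through $x'$.

If $f = 0$ then $y(x') = y(x)$.  If $f < 0$ then the segment from $z$
to $y(x')$ crosses the floor of $x$ inside $Q_{x'}$, which is
impossible.  If $f > 0$ then this sheet lies above $z$, and the
segments to $y(x)$ and $y(x')$ leave $z$ in nearly opposite
directions.  It follows that $y(x)$ takes at most two values as $x$
varies.  Thus the set in~(\ref{Overlap}) lies in two intrinsic disks
of radius $3\delta$.  This proves the claim.

\vspace{1.5mm}
{\em Counting.}
Let $\mu$ be a finite measure on $M$ and let $\cover{\mu}$ be its lift
to $\HH^3$.  The set of pairs $(x,z)$ with $z \in Q_x$ is invariant
under $\pi_1(M)$.  Apply Fubini's theorem to its quotient, and
use~(\ref{Overlap}), to obtain
\begin{equation}
\label{Transport}
\int_{H \setminus B(p,1/4)} \cover{\mu}(Q_x) \, dx
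\leq 60 \delta^2 \mu(M).
\end{equation}
Taking $\mu$ to be volume, we find that the thick points of $H$ have
area at most $60 \vol(M)/\delta$.

Call a thin point $x$ {\em obstructed} if $\cover{H}$ meets $Q_x$ in a
point $z$ lying over $D(x,\delta)$.  Intersect $\cover{H}$ with the
ball of radius $\delta$ about $z$, and take the component containing
$z$.  This component misses the floor and the ceiling.  So it lies in
$Q_x$ and consists of wild points.  By the monotonicity formula its
area is at least $\pi \delta^2$.  Now take $\mu$ in~(\ref{Transport})
to be the area measure of $B(p,1/4)$.  We find that the obstructed
points of $H$ have area at most $20 c_1$.

Call the remaining thin points {\em clear}.  Since $1 \lesssim
\vol(M)$, the points of $H$ which are not clear have area $\lesssim
\vol(M)$.

\vspace{1.5mm}
{\em The bundle.}
Consider the closed round balls in $\cover{V}$, of radius less than
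$\delta$, which meet $\cover{H}$ in exactly two points, both in
$\cover{H}_0$.  Let $\cover{P}$ be the set of these points of contact.
The balls tangent to $\cover{H}$ at a given point, on a given side,
are nested.  So each $y \in \cover{P}$ determines its ball, and hence
a second point of contact $\iota(y)$.

As $c_1 \delta$ is small, a ball of radius less than $\delta$ which is
tangent to a sheet meets that sheet only once.  Thus $y$ and
$\iota(y)$ lie on distinct, nearly parallel, sheets.  By the implicit
function theorem the nearby points equidistant from the two sheets
form a smooth surface.  Its projections to the sheets are nearly
isometric.  Therefore $\cover{P}$ is open, and $\iota$ is smooth and
stretches by at most two.

Join $y$ to $\iota(y)$ by two radii of the ball.  These radii are
shortest paths from the center to $\cover{H}$, so the arcs of distinct
balls are disjoint.  The arcs are therefore the fibres of an
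$I$-bundle over the surface of centers.  Since $\pi_1(M)$ acts freely
on the centers, this descends to an $I$-bundle in $V$.  Its horizontal
boundary is an open set $P' \subset H$.

Suppose that $x$ is clear.  Over $D(x,\delta)$ the region between
floor and ceiling lies in $\cover{V}$ and has height less than
$\delta/8$.  Inflate a ball in this region, tangent to the floor at $y
\in D(x,\delta/2)$, until it touches the ceiling.  This shows that
$D(x,\delta/2) \subset \cover{P}$.  So the function
$$\phi = \min\{\delta/2, \ \dist(\cdot, H \setminus P')\}$$
equals $\delta/2$ at every clear point of $H$.

On $P'$ define $\psi = \min\{\phi, \phi \circ \iota\}$.  This is
$\iota$-invariant and locally $2$-Lipschitz.  The set $\{\psi \geq
s\}$ is compact for $s > 0$.  The complement in $H$ of $\{\psi =
\delta/2\}$ has area $\lesssim \vol(M)$.  Smooth $\psi$ slightly,
keeping it invariant.  By the coarea formula there is a regular value
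$s \in (\delta/8, 3\delta/8)$ whose level set has length $\lesssim
\vol(M)$.  The fibres ending in $P = \{\psi \geq s\}$ form the desired
window.
\end{proof}

There may be no essential disk disjoint from a given window.  For
instance, the window may be all of $V$ apart from a collar of one
annulus.  The next proposition, which is purely topological, shows
that a single further cut is enough.

\begin{proposition}
\label{AvoidWindow}
Suppose that $\win$ is a window in $V$ with horizontal boundary $P$.
Then there is a point $q \in H$ with the following property.  For
every large subsurface $\Theta$ containing $q$ there is an essential
disk $D \subset V$ whose boundary can be isotoped off of the large
components of
$$P_\Theta = P \setminus \left( \Theta \cup \iota(\Theta \cap P)
\right).$$
\end{proposition}

\begin{proof}
If some essential disk can be isotoped off of the large components of
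$P$ then any $q$ will do.  So assume that there is no such disk.  By
Dehn's lemma, a curve of $\bdy P$ which is null-homotopic in $V$ is
then trivial in $H$.  Thus each frontier annulus is either
incompressible in $V$, or is {\em trivial}, meaning that both of its
boundary curves bound disks in $H$.

Discard every component of $\win$ which contains no large component of
$P$.  Let $\win_0$ be a remaining component, with horizontal boundary
$P_0$.  We claim that no component of $P_0$ lies in a disk of $H$.  If
one does, then $\win_0$ is a product and $\pi_1(\win_0)$ has trivial
image in $\pi_1(V)$.  So all curves of $\bdy P_0$ are trivial in $H$,
and the large component of $P_0$ is the complement of a union of
disks.  But then $\pi_1(H)$ has trivial image in $\pi_1(V)$, a
contradiction.

It follows that the two disks in $H$ bounded by a trivial frontier
annulus of $\win_0$ miss the interior of $P_0$, and so miss each
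other.  Together with the annulus they bound a ball in $V$, lying
outside $\win_0$.  This ball contains none of the remaining
components.  Extend the $I$-bundle structure across all such balls.
We obtain a window $\win^+$, with base $F^+$, whose frontier annuli
are incompressible.  Its horizontal boundary $P^+$ is an essential
subsurface containing every large component of $P$.

Choose an essential disk meeting the frontier of $\win^+$ transversely
and in as few components as possible.  The disk does not lie outside
$\win^+$, by assumption.  It does not lie inside, since $P^+$ is
$\pi_1$-injective in $\win^+$.  So the intersection is nonempty.
Surgery along innermost curves and outermost arcs in the annuli shows
that it consists of spanning arcs, which we may take to be fibres.

Let $D_0$ be an outermost subdisk, cut off by a fibre of the frontier
annulus $R$.  Then $D_0$ lies outside $\win^+$, because a fibre is not
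homotopic in $\win^+$, relative to its ends, into $P^+$.
Boundary-compress $R$ along $D_0$.  This gives a disk disjoint from
$\win^+$, which must be inessential.  As $R$ is incompressible and $V$
is irreducible, $R$ is parallel to an annulus $T \subset H$ across a
solid torus $X$.  No component of $P^+$ fits inside $T$, so $X \cap
\win^+ = R$.  Pick $q \in T$.

Now suppose that $\Theta$ is given.  Let $\gamma \subset \bdy F^+$ be
the curve below $R$.  Let $G \subset F^+$ be the union of $\bdy F^+$,
the disks added to the base, and the image of $\Theta \cap P^+$.  The
interiors of the large components of $P_\Theta$ lie over the
complement of $G$.  Let $G_0$ be the component of $G$ containing
$\gamma$.

Suppose that $G_0$ lies in a collar of $\gamma$.  Then $G_0$ meets no
other curve of $\bdy F^+$.  Since $\Theta$ is connected and meets $T$,
it lies in the union of $T$ with the preimage of $G_0$.  This union is
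contained in an annulus, contradicting the largeness of $\Theta$.

So $G_0$ lies in no collar of $\gamma$.  Hence a thin regular
neighborhood of $G_0$ contains an embedded arc, with both ends on
$\gamma$, which is essential in $F^+$.  Take the rectangle of fibres
over this arc.  Attach disjoint meridian disks of $X$ along its two
vertical sides, and call the resulting disk $D$.  Then $\bdy D$
consists of two essential arcs in $P^+$ and two spanning arcs of $T$.
It forms no bigon with $\bdy P^+$, so $D$ is essential.  Finally,
$\bdy D$ meets the large components of $P_\Theta$ only in a thin
collar of their boundary.
\end{proof}

We can now prove the theorems of Section~\ref{Definitions}.

\begin{theorem}
\label{B}
Suppose that $M = V \cup_H W$ is hyperbolic.  Then there are essential
disks $D \subset V$ and $E \subset W$, and an essential subsurface $Z
\subset H$ missing both, with
$$\chi(Z) - \chi(H) \lesssim \vol(M) + \log g(H).$$
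\end{theorem}

\begin{proof}
Suppose first that there are essential disks $D$ and $E$ whose
boundaries meet at most twice.  Remove a regular neighborhood of $\bdy
D \cup \bdy E$ from $H$ and discard all disks and annuli.  What
remains is an essential subsurface $Z$ with $\chi(Z) \leq \chi(H) +
2$.

This deals with weakly reducible splittings.  It also deals with the
second alternative of Theorem~\ref{Existence}.  There one handlebody
is the $I$-bundle over a closed surface with a disk removed.  The
removed disk is essential in the other handlebody, and it meets the
rectangle over an essential arc twice.

So we may assume that $H$ is minimal, with index at most one.
Proposition~\ref{BigWindow} gives a window in $V$, and
Proposition~\ref{AvoidWindow} gives a point $q$.  Choose $\Theta$ by
Lemma~\ref{SmallLarge}.  Let $D$ be the resulting disk and write $P_V$
for $P_\Theta$.  Since $\iota$ stretches by at most two,
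$$\size(H \setminus P_V) \leq \size(H \setminus P) + 5 \size(\Theta)
\lesssim \vol(M) + \log g.$$
Obtain $E$ and $P_W$ from $W$ in the same way.

Let $\Omega$ be the union of the cores of the components of $P_V \cap
P_W$.  Each large component of $P_V \cap P_W$ lies in a large
component of $P_V$ and in a large component of $P_W$.  So, after
isotoping $\bdy D$ and $\bdy E$ to be geodesics, both miss $\Omega$.
Let $Z \subset \Omega$ be an essential subsurface onto which $\Omega$
deformation retracts.

Sum Lemma~\ref{Isoperimetric} over all components of $P_V \cap P_W$.
This gives
$$\area(H \setminus \Omega) \leq \size(H \setminus P_V) + \size(H
\setminus P_W) \lesssim \vol(M) + \log g.$$
By the Gauss--Bonnet formula and Lemma~\ref{OnePoint},
$$2\pi \left( \chi(Z) - \chi(H) \right) = \int_{H \setminus \Omega}
(-K) \leq c_1 + \left( 1 + c_1^2/2 \right) \area(H \setminus
\Omega).$$
The theorem follows.
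\end{proof}

\begin{theorem}
\label{A}
There is a universal constant $C$ so that every full splitting $H$ of
a closed orientable three-manifold $M$ has $g(H) \leq C \vol(M)$.
Also, $g(H) \leq Ct$ if $M$ has a triangulation with $t$ tetrahedra.
\end{theorem}

\begin{proof}
By Remark~\ref{Hyperbolic} the manifold is hyperbolic, so
Theorem~\ref{B} applies.  A nonempty essential subsurface contains an
essential curve.  As $H$ is full, $Z$ must be empty.  Thus $2g - 2
\lesssim \vol(M) + \log g$.  Once $g$ exceeds a universal constant the
logarithm may be absorbed by the left-hand side.  The smaller genera
are covered by the inequality $1 \lesssim \vol(M)$.  So $g \lesssim
\vol(M) \lesssim t$.
\end{proof}

\section{Questions}
\label{Questions}

The argument leaves the following matters open.

\begin{itemize}
\item
Can the logarithm be removed from Theorem~\ref{B}?  It enters only
through Lemma~\ref{SmallLarge}.

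\item
We have not computed the constant in Theorem~\ref{A}.  What is the
infimum of $\vol(M)/g(H)$, taken over all full splittings?

\item
Does Theorem~\ref{B} hold for splittings of cusped hyperbolic
manifolds into compression bodies?

\item
The bound $g(H) \leq Ct$ is a combinatorial statement.  Does it have a
proof which avoids geometrization?
\end{itemize}

\end{document}
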